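\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\sg}{\sigma}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddc}{dd^c}

\newtheorem{ithm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}

\title[Tamed complex threefolds]{Complex threefolds whose complex submanifolds are symplectic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A symplectic form on a complex manifold makes all complex
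submanifolds symplectic exactly when, up to sign, it tames the complex
structure. The Streets--Tian conjecture predicts that a compact
manifold with such a form is K\"ahler. We prove this for threefolds,
apart from one numerical case: a tamed threefold either is K\"ahler or
satisfies $h^{0,2}=h^{2,0}+1$. We show that the second alternative is
impossible if there is a nonconstant meromorphic function or a nonzero
holomorphic $1$-form. We do not know whether it ever occurs.

We also rule it out in generalized K\"ahler geometry. As a result,
both complex structures of a compact six-dimensional generalized
K\"ahler manifold of symplectic type admit K\"ahler metrics. The proofs
combine Hodge theory for spinors with a convexity property of
Monge--Amp\`ere volumes.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s:intro}

\subsection{Motivation}

This paper asks how far a manifold that is both complex and symplectic
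can be from being K\"ahler. Ben-Bassat and Boyarchenko \cite{BB}
introduced a notion of generalized complex submanifold which yields the
complex submanifolds of a complex manifold and the symplectic
submanifolds of a symplectic one. On a K\"ahler manifold both
structures are present, and the first class of submanifolds is
contained in the second.

\smallbreak

Suppose conversely that a compact complex manifold $(X,I)$ has a
symplectic form $\Om$ for which this inclusion holds, for all locally
closed submanifolds. Up to the sign of $\Om$, this means that $\Om$
\emph{tames} $I$, that is, $\Om(v,Iv)>0$ for $v\neq0$ (Proposition
\ref{p:sub}). We then call $X$ \emph{tamed}; the term
``Hermitian-symplectic'' is also in use. Must $X$ be K\"ahler? The
question was raised by Li and Zhang \cite{LZ} and by Streets and Tian
\cite{ST}, and a positive answer is known as the Streets--Tian
conjecture.

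\smallbreak

The same question arises inside generalized complex geometry. A
generalized K\"ahler structure is a commuting pair of generalized
complex structures satisfying a positivity condition. It is \emph{of
symplectic type} if one member of the pair is a $B$-field transform of
a symplectic structure. It then determines two complex structures
$I_\pm$ tamed by a single symplectic form \cite{Gu2}, \cite{EFG}. The
general constructions of Gualtieri \cite{Gu2} and Goto \cite{Go} start
from a K\"ahler manifold, and the convergence theorem of \cite{AFSU} for
the generalized Calabi--Yau problem assumes a K\"ahler background. One
would like to know whether such a background always exists.

\smallbreak

The Streets--Tian conjecture holds for surfaces \cite{LZ}, \cite{ST}.
In higher dimensions it has been verified for special classes,
including manifolds bimeromorphic to K\"ahler ones \cite{Ch1}, twistor
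spaces \cite{Ve}, nilmanifolds \cite{EFV} and various solvmanifolds
\cite{FKV}. Dinew and Popovici \cite{DiP} reduced the three-dimensional
case to the existence of a critical point of a certain functional. As
far as we know, the conjecture was open for threefolds even under the
assumption that $h^{0,2}=0$, or that the $\partial\dbar$-lemma holds.

\subsection{Main results}

Our main theorem shows that two Hodge numbers decide whether a tamed
threefold is K\"ahler.

\begin{ithm}\label{it:1}
Let $X$ be a compact complex threefold tamed by a symplectic form
$\Om$. Then $h^{0,2}-h^{2,0}$ is equal to $0$ or $1$.
\begin{enumerate}[(a)]
\item If $h^{0,2}=h^{2,0}$, then $X$ is K\"ahler. More precisely, there
is a holomorphic $2$-form $\sg$ such that $\Om-\sg-\bar\sg$ is
cohomologous to a K\"ahler form.
\item If $h^{0,2}=h^{2,0}+1$, then $\int_X x^2\wedge\Om<0$ for every
closed real $(1,1)$-form $x$ which is not exact.
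\end{enumerate}
\end{ithm}

We have neither excluded case (b) nor found an example of it. Thus we
reduce the three-dimensional conjecture to this case, but do not prove
it in full. Case (b) is, however, very restrictive.

\begin{ithm}\label{it:2}
A tamed compact complex threefold $X$ is K\"ahler if any one of the
following holds:
\begin{enumerate}[(a)]
\item $X$ satisfies the $\partial\dbar$-lemma;
\item $X$ contains infinitely many irreducible surfaces, as it does if
it has a nonconstant meromorphic function;
\item $X$ has a nonzero holomorphic $1$-form;
\item $c_1(X)\neq0$ in $H^2(X,\bR)$ and $c_1(X)^2\cdot[\Om]\geq0$;
\item $X$ belongs to a connected family of tamed threefolds with a
K\"ahler member.
\end{enumerate}
It is projective if $h^{0,2}=0$, and in particular if its canonical
bundle is trivial and $b_1(X)=0$.
\end{ithm}

In the generalized K\"ahler setting no exception remains.

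\begin{ithm}\label{it:3}
Let $(M,\Om,I_+,I_-)$ be a compact generalized K\"ahler manifold of
symplectic type and of real dimension $6$. Then $(M,I_+)$ and $(M,I_-)$
admit K\"ahler metrics.
\end{ithm}

The proof of Theorem \ref{it:1} has a linear and a nonlinear half. In
the first, the pure spinor $e^{i\Om}$ is used to compute the signature
of the Mukai pairing on a part of the cohomology. This gives the
dichotomy. In case (a) it also gives a closed $(1,1)$-form $\al$
cohomologous to a taming form.

\smallbreak

In the second half we show that $\al$ represents a K\"ahler class. Let
$\om$ be the $(1,1)$-part of the taming form. We try to keep $\om+t\al$
positive, modulo $i\partial\dbar$-exact forms, as $t\to\infty$. The
difficulty is that $\om$ is not closed, so that Monge--Amp\`ere volumes
are not cohomological and might collapse to zero. The key observation is
that in dimension three the infimum of these volumes is a \emph{strictly
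convex} function of $t$ (Proposition \ref{p:convex}). It therefore
cannot tend to zero at both ends of its interval of definition.
Roughly speaking, it has to do so at the left end, and this protects the
right end.

\subsection{Structure of the paper}

The linear algebra is in \S\ref{s:linalg} and the Hodge theory is in
\S\ref{s:hodge}. The nonlinear half occupies \S\ref{s:pos}, which does
not depend on the two preceding sections. Each section opens with a
summary, which also names the sources of the ideas used in it. Apart
from one very short argument, the proofs are collected in
\S\ref{s:proofs}.

\subsection{Notation and conventions}

Compact manifolds are assumed connected. We write
$\ddc=i\partial\dbar$, and we often omit wedge signs. A form killed by
$\ddc$ is \emph{pluriclosed}. A \emph{curve} or \emph{surface} in $X$ is
an irreducible closed analytic subset of dimension $1$ or $2$. We denote
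by $\cA^{p,q}$ the smooth $(p,q)$-forms, and by $F^pH^k\subset
H^k(X,\bC)$ the Hodge filtration.

\smallbreak

A taming form is always decomposed as
\[
\Om=\om+\be+\bar\be,\qquad \om\in\cA^{1,1},\quad \be\in\cA^{2,0}.
\]
The taming condition says that $\om>0$. Since $\partial\om=-\dbar\be$,
the form $\om$ is pluriclosed. The form $\be\bar\be$ is semipositive,
and on a surface and a threefold, respectively, we have
\begin{equation}\label{e:pf}
\Om^2=\om^2+2\be\bar\be,\qquad \Om^3=\om^3+6\,\om\be\bar\be.
\end{equation}
In particular, the top power of $\Om$ has positive integral over every
curve, surface and threefold.

\section{Linear algebra of taming forms}\label{s:linalg}

\subsection{Summary}
We express the taming condition in terms of subspaces. We then describe
the grading that a taming form induces on spinors, and its refinement to
a bigrading. These gradings are versions of those of Cavalcanti
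\cite{Ca} and Gualtieri \cite{Gu1}. Throughout, $V$ is a real vector
space of dimension $2n$ with a complex structure $I$ and a symplectic
form $\Om$.

\subsection{Subspaces}

\begin{prop}\label{p:sub}
Every generalized complex subspace of $(V,I)$, in the sense of
\cite{BB}, is a generalized complex subspace of $(V,\Om)$ if and only if
$\Om$ or $-\Om$ tames $I$.
\end{prop}
\begin{proof}
By \cite[\S3.2]{BB}, the first condition says that $\Om$ is
nondegenerate on every complex subspace. This is equivalent to
$\Om(v,Iv)\neq0$ for all $v\neq0$, and $V\setminus\{0\}$ is connected.
\end{proof}

\subsection{Spinors}
From now on $\Om$ tames $I$. Let $S=\bigwedge^\bullet V_\bC^*$, and let
$\psi\mapsto\psi^\top$ be the antiautomorphism of $S$ fixing $V_\bC^*$.
The Mukai pairing gives a sesquilinear form with values in top-degree
forms,
\[
Q(\psi,\psi')=i^{-n}\bigl[\psi\wedge\bar\psi'^{\,\top}\bigr]_{\rm top}.
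\]
Its sign is measured against the complex orientation. Let
$S^{\bullet,\leq q}$ be the span of the forms of antiholomorphic degree
at most $q$, and put
\[
P_q=e^{i\Om}\wedge S^{\bullet,\leq q},\qquad
W_q=P_q\cap\overline{P_{n-q}}.
\]
A superscript $\epsilon\in\{0,1\}$ selects the even or the odd part.

\begin{prop}\label{p:grading}
We have $P_q=\bigoplus_{j\leq q}W_j$ and $\overline{W_q}=W_{n-q}$. The
form $Q$ is Hermitian, the spaces $W_q^\epsilon$ are mutually
$Q$-orthogonal, and $Q$ is definite on $W_q^\epsilon$ with sign
$(-1)^{q+\epsilon}$.
\end{prop}

\subsection{The adjoint complex structure}
Write $I_+=I$, and define $I_-$ by
\begin{equation}\label{e:adj}
\Om(I_+u,v)=-\Om(u,I_-v).
\end{equation}
This relation is symmetric in $I_+$ and $I_-$, and $I_-$ is again a
complex structure tamed by $\Om$. Let $S_-^{\leq p,\bullet}$ be the span
of the forms of holomorphic degree at most $p$ for $I_-$. Let $S^{\leq
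k}$ be the span of the forms of total degree at most $k$.

\begin{prop}\label{p:bigrading}
There is a decomposition $S=\bigoplus_{0\leq q,p\leq n}U_{q,p}$, where
$U_{q,p}$ has the parity of $p+q$, such that
$\overline{U_{q,p}}=U_{n-q,n-p}$ and
\[
W_q=\bigoplus_pU_{q,p},\qquad
e^{i\Om}S_-^{\leq p,\bullet}=\bigoplus_{q;\ j\leq p}U_{q,j},\qquad
e^{i\Om}S^{\leq k}=\bigoplus_{q+p\leq k}U_{q,p}.
\]
\end{prop}

\section{Hodge theory of tamed manifolds}\label{s:hodge}

\subsection{Summary}
The grading $W_\bullet$ descends to cohomology. The underlying identity
between Laplacians is essentially due to Cavalcanti \cite{Ca}, and to
Gualtieri \cite{Gu1} in the generalized K\"ahler case. We include a
proof in the form we need. From it we deduce the dichotomy for
threefolds, and a comparison of the Hodge numbers of $I_+$ and $I_-$.

\subsection{The decomposition of cohomology}
Let $X$ be a compact complex $n$-fold tamed by $\Om$. Put
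$\cF_q=\bigoplus_kF^{k-q}H^k$. This is the space of classes of closed
forms of antiholomorphic degree at most $q$. For $u,v\in
H^\bullet(X,\bC)$ put
\[
Q_\Om(u,v)=i^{-n}\int_Xu\wedge\bar v^{\top}\wedge e^{2i\Om}
=\int_XQ(e^{i\Om}u,e^{i\Om}v).
\]

\begin{thm}\label{t:hodge}
The Fr\"olicher spectral sequence of $X$ degenerates at $E_1$. There is
a $Q_\Om$-orthogonal decomposition
$H^\bullet(X,\bC)=\bigoplus_{q,\epsilon}H_q^\epsilon$ such that
\[
\cF_q^\epsilon=\bigoplus_{j\leq q}H_j^\epsilon,\qquad
\dim H_q^\epsilon=\sum_{p+q\equiv\epsilon \bmod 2}h^{p,q},
\]
and $Q_\Om$ is definite on $H_q^\epsilon$ with sign $(-1)^{q+\epsilon}$.
\end{thm}

In particular, holomorphic forms on $X$ are closed.

\subsection{Threefolds}

\begin{prop}\label{p:dich}
If $n=3$, then $h^{2,0}\leq h^{0,2}\leq h^{2,0}+1$.
\begin{enumerate}[(a)]
\item If $h^{0,2}=h^{2,0}$, there is a holomorphic $2$-form $\sg$ such
that $\Om-\sg-\bar\sg$ is cohomologous to a closed real $(1,1)$-form.
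\item If $h^{0,2}=h^{2,0}+1$, then $\int x^2\Om<0$ for every closed real
$(1,1)$-form $x$ which is not exact.
\end{enumerate}
\end{prop}

\subsection{Generalized K\"ahler structures}

\begin{defin}[cf. \cite{Gu2}, \cite{EFG}]
A \emph{generalized K\"ahler structure of symplectic type} consists of a
symplectic form $\Om$ and two integrable complex structures $I_\pm$,
tamed by $\Om$ and related by \eqref{e:adj}.
\end{defin}

\begin{prop}\label{p:gk}
On a compact generalized K\"ahler manifold of symplectic type, the Hodge
numbers of $I_\pm$ satisfy $h_+^{0,2}\leq h_-^{2,0}$ and $h_-^{0,2}\leq
h_+^{2,0}$.
\end{prop}

\section{Positivity on tamed threefolds}\label{s:pos}

\subsection{Summary}
The goal of this section is the following result.

\begin{thm}\label{t:kahler}
Let $X$ be a compact complex threefold and $\al$ a closed real
$(1,1)$-form which is cohomologous to a taming symplectic form. Then
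$\al+\ddc u$ is a K\"ahler form for some $u\in C^\infty(X)$.
\end{thm}

The outer framework is the continuity method of Demailly and P\u aun
\cite{DP}, and Lemma \ref{l:nbhd} is their gluing argument. Lemma
\ref{l:low} follows Buchdahl \cite{Bu} and Lamari \cite{La}. Lemma
\ref{l:big} uses a device of Chiose \cite{Ch2}, in the form given to it
by Popovici \cite{Po}. The lower volume was studied by Guedj and Lu
\cite{GL}. What is new here is its convexity, together with the way
Lemmas \ref{l:cut} and \ref{l:mono} deal with the surfaces in $X$.

\subsection{Recollections}\label{ss:recall}
Let $N$ be a compact complex manifold of dimension $m$. A
\emph{Gauduchon form} on $N$ is a strictly positive pluriclosed
$(m-1,m-1)$-form. We use the following published results.
\begin{enumerate}
\item[(G)] \cite{Ga} If $m\geq2$ and $\theta$ is a Hermitian metric,
then $G=\rho\,\theta^{m-1}$ is a Gauduchon form for some function
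$\rho>0$. If a real $(1,1)$-form $z$ has $\int z\wedge G=0$, then
$(z+\ddc u)\wedge G=0$ for some smooth $u$.
\item[(L)] \cite[Lemme 3.3]{La} If a smooth real $(1,1)$-form $\chi$,
not necessarily closed, has $\int\chi\wedge G\geq0$ for all Gauduchon
forms $G$, then $\chi+\ddc\psi\geq0$ for some quasi-plurisubharmonic
function $\psi$.
\item[(TW)] \cite{TW} For every Hermitian metric $\theta$ and smooth
volume form $\mu$, there is a smooth $\phi$ such that
$\theta+\ddc\phi>0$ and $(\theta+\ddc\phi)^m$ is a constant multiple of
$\mu$.
\item[(D)] \cite{De} If $\chi+\ddc\psi$ dominates a Hermitian metric for
some quasi-plurisubharmonic $\psi$, then $\psi$ can be chosen smooth
outside a proper analytic subset.
\item[(P)] \cite[Lemma 2.1]{DP} Given a Hermitian metric $\eta$ and a
proper analytic subset $Z$, there is a smooth function $r$ on
$N\setminus Z$ which tends to $-\infty$ at $Z$ and satisfies $\ddc
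r\geq-\eta$.
\end{enumerate}

\subsection{Subvarieties}
In this subsection $X$ is a compact threefold tamed by $\Om$.

\begin{defin}
A smooth real $(1,1)$-form $\chi$ on a compact complex manifold is
\emph{big} if $\chi+\ddc\psi$ dominates a Hermitian metric for some
quasi-plurisubharmonic $\psi$. A form on $X$ is \emph{big on} an
irreducible analytic subset $Y$ if it becomes big on a resolution of $Y$
which is an isomorphism over the smooth locus. It is \emph{ample along}
an analytic subset $Z$ if $\chi+\ddc u>0$ on a neighborhood of $Z$ for
some $u\in C^\infty(X)$. It is \emph{ample} if this holds for $Z=X$.
\end{defin}

\begin{lem}\label{l:low}
A pluriclosed real $(1,1)$-form $\chi$ is big on a curve $C$ if
$\int_C\chi>0$. It is big on a surface $Y$ if $\int_Y\chi^2>0$ and
$\int_Y\chi\om>0$.
\end{lem}

\begin{lem}\label{l:nbhd}
Let $Z\subseteq X$ be an analytic subset, possibly all of $X$. If $\chi$
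is big on every irreducible analytic subset of $Z$ of positive
dimension, then $\chi$ is ample along $Z$.
\end{lem}

The next two lemmas will be used when $X$ contains finitely many and
infinitely many surfaces, respectively.

\begin{lem}\label{l:cut}
Suppose that $\Om$ is cohomologous to a closed real $(1,1)$-form $\al$,
and let $Z$ be a proper analytic subset. Then $\Om$ is cohomologous to a
taming form whose $(2,0)$-part vanishes near $Z$.
\end{lem}

\begin{lem}\label{l:div}
If $X$ contains infinitely many surfaces, there is a closed real
$(1,1)$-form $x$ such that $\int x^2\Om\geq0$, $\int x\,\Om^2>0$, and
$\int x\,G>0$ for every Gauduchon form $G$.
\end{lem}

\subsection{The lower volume}\label{ss:vol}
Now suppose that $\Om$ is cohomologous to a closed real $(1,1)$-form
$\al$, and put $\mathsf V=\int\Om^3>0$. The \emph{lower volume} of an
ample form $\chi$ is
\[
v(\chi)=\inf\Bigl\{\int_X\theta^3\ \Big|\
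\theta=\chi+\ddc\phi>0,\ \phi\in C^\infty(X)\Bigr\}\geq0.
\]
Let $J$ be the set of $t\in\bR$ for which $\chi_t=\om+t\al$ is ample. It
is an open interval containing $0$. We write $v(t)=v(\chi_t)$.

\begin{prop}\label{p:convex}
We have $J\subseteq(-1,\infty)$ and $v(t)\leq(1+t)^3\mathsf V$. The
function $v$ is strictly convex on $J$.
\end{prop}

\begin{lem}\label{l:big}
Let $a_j\to a$ and $b_j\to b$. If the forms $a_j\om+b_j\al$ are ample
and their lower volumes are at least $\de>0$, then $a\om+b\al$ is big on
$X$.
\end{lem}

\begin{lem}\label{l:mono}
If $X$ contains infinitely many surfaces, then $v(t)\geq v(0)$ for all
positive $t\in J$.
\end{lem}

\begin{rem}
Proposition \ref{p:convex} rests on the fact that
$\int(\om+\ddc\phi)^3$ is an affine function of $\phi$. In dimension $n$
the corresponding integral is a polynomial of degree up to $n-2$ in
$\phi$, and our argument does not apply. In case (b) of Theorem
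\ref{it:1} it fails for a different reason: there is no closed
$(1,1)$-form $x$ with $\int x^2\Om>0$ to take the place of $\al$.
\end{rem}

\section{Proofs}\label{s:proofs}

\subsection{Summary}
We prove the statements of \S\S\ref{s:linalg}--\ref{s:pos} in order,
leaving Theorem \ref{t:kahler} until after its lemmas. The theorems of
the introduction are deduced at the end.

\subsection{Proofs for section \ref{s:linalg}}

\begin{proof}[Proof of Proposition \ref{p:grading}]
The form $B=i(\bar\be-\be)$ is real, and $i\Om=B+i\om+2i\be$.
Multiplication by $e^{2i\be}$ preserves $S^{\bullet,\leq q}$.
Multiplication by $e^B$ preserves $Q$, parity and conjugation. So we may
assume that $\Om=\om=\sum_k\om_k$, where $\om_k=i\,dz_k\wedge d\bar
z_k$.

Then $S$ has a basis of products $\psi_1\cdots\psi_n$, where $\psi_k$ is
one of
\[
e^{i\om_k},\qquad dz_k,\qquad d\bar z_k,\qquad e^{-i\om_k}.
\]
Give these four elements the weights $0,0,1,1$. The space $P_q$ is
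spanned by the products of total weight at most $q$, and conjugation
replaces the weight $q$ by $n-q$. Hence $W_q$ is spanned by the products
of weight $q$.

For $n=1$ the four elements are mutually orthogonal, and their squares
under $Q$ are $2\om$, $-\om$, $\om$, $-2\om$. These have the stated
signs. The general case follows because $Q$ is multiplicative on the
products above.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:bigrading}]
For $u\in V_\bC$ consider the operators
\[
a(u)=\iota_u-i(\iota_u\Om)\wedge,\qquad
a^\dagger(u)=\iota_u+i(\iota_u\Om)\wedge.
\]
They satisfy $a(u)(e^{i\Om}\psi)=e^{i\Om}\iota_u\psi$ and
$\overline{a(u)}=a^\dagger(\bar u)$. Their only nonzero anticommutators
are $\{a(u),a^\dagger(w)\}=-2i\,\Om(u,w)$.

Let $A$ be the space of $(0,1)$-vectors for $I_+$, and $A'$ the space of
$(1,0)$-vectors for $I_-$. By \eqref{e:adj}, $\Om(A,\bar A')=0$. By the
taming condition, the Hermitian form $-2i\,\Om(u,\bar u)$ is definite on
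$A$ and on $A'$. Hence $V_\bC=A\oplus A'$, and $S$ is the Fock space of
these operators with vacuum $e^{i\Om}$. Let $U_{q,p}$ be spanned by the
results of applying to the vacuum $q$ operators from $a^\dagger(\bar A)$
and $p$ operators from $a^\dagger(\bar A')$.

These are the joint eigenspaces of two number operators. Conjugation
takes each number operator to $n$ minus itself, so
$\overline{U_{q,p}}=U_{n-q,n-p}$. The spinors killed by all products of
$q+1$ operators from $a(A)$ form the space $\bigoplus_{j\leq
q,\,p}U_{j,p}$. By the formula for $a(u)$ they also form $P_q$. This
identifies $W_q$. The other two identities follow in the same way from
$A'$ and from $V_\bC$.
\end{proof}

\subsection{Proofs for section \ref{s:hodge}}

\begin{proof}[Proof of Theorem \ref{t:hodge}]
We apply Proposition \ref{p:grading} at each point, and use the same
letters for spaces of sections. Since $\Om$ is closed and $I$ is
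integrable, $dP_q\subseteq P_{q+1}$. The conjugate inclusion also holds.
Therefore $d=d_++d_0+d_-$, where the three terms change the grading
$W_\bullet$ by $1$, $0$ and $-1$. The equation $d^2=0$ gives
\begin{equation}\label{e:dsq}
d_\pm^2=0,\qquad\{d_\pm,d_0\}=0,\qquad d_0^2+\{d_+,d_-\}=0.
\end{equation}

Let $C$ act by $(-1)^{q+\epsilon}$ on $W_q^\epsilon$. Then $\int
Q(C\psi,\psi')$ is a positive definite inner product. Stokes' theorem
gives $\int Q(d\psi,\psi')=\int Q(\psi,d\psi')$. As $d$ reverses parity,
its adjoint is
\[
d^*=CdC=d_+-d_0+d_-=d-2d_0 .
\]
In particular $d_+^*=d_-$. By \eqref{e:dsq},
\[
\Delta:=\{d,d^*\}=-2\{d,d_0\}=-4d_0^2=4\{d_+,d_+^*\}.
\]
The operator $\Delta$ is elliptic, because the symbol sequence of $d$ is
exact. It preserves each $W_q^\epsilon$. So the space of harmonic forms
splits as $\cH=\bigoplus\cH_q^\epsilon$, and it is isomorphic to the
cohomology of $d$ and to that of $d_+$.

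Multiplication by $e^{i\Om}$ identifies $\bigoplus_p\cA^{p,q}$ with
$P_q/P_{q-1}\cong W_q$, and it takes $\dbar$ to $d_+$. This gives
$\dim\cH_q^\epsilon=\sum_{p+q\equiv\epsilon}h^{p,q}$. Hence $\sum
b_k=\sum h^{p,q}$, which is the degeneration statement.

Harmonic projection preserves the grading. So the classes of closed
forms in $P_q$ are exactly the classes of elements of $\bigoplus_{j\leq
q}\cH_j$. On the other hand, these classes form $e^{i[\Om]}\cF_q$. The
spaces $H_q^\epsilon=e^{-i[\Om]}[\cH_q^\epsilon]$ therefore have the
required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:dich}]
By Theorem \ref{t:hodge}, the form $Q_\Om$ is nondegenerate on
\[
E:=\cF_1^0=H^0\oplus F^1H^2\oplus F^3H^4,
\]
and its positive index there is $1+h^{2,0}$. For $u,u'\in H^2$ and
$y,y'\in H^4$ one computes
\begin{gather*}
Q_\Om(1,1)=\tfrac43\int\Om^3,\qquad Q_\Om(u,1)=-2i\int u\,\Om^2,\qquad
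Q_\Om(u,u')=2\int u\,\bar u'\,\Om,\\
Q_\Om(y,u)=-i\int y\,\bar u,\qquad Q_\Om(y,y')=0.
\end{gather*}
Thus $K=F^3H^4$ is isotropic. Its dimension is $h^{3,1}=h^{0,2}$, by
degeneration and Serre duality. Hence $h^{0,2}\leq1+h^{2,0}$.

Next we claim that the map $\sg\mapsto[\bar\sg]$, from holomorphic
$2$-forms to $H^{0,2}_{\dbar}(X)$, is injective. Adding the real part of
a holomorphic $2$-form to $\Om$ gives another taming form with the same
$\om$. So in proving the claim we may assume that $\be$ is orthogonal to
all holomorphic $2$-forms for the inner product
$\int\be_1\bar\be_2\,\om$. Then
$\int\sg'\Om^2=2\int\sg'\bar\be\,\om=0$ for all holomorphic $\sg'$.

Suppose that $\sg\neq0$ is holomorphic and $\bar\sg=\dbar\bar\gamma$.
Then $\bar\sg-d\bar\gamma$ has type $(1,1)$, so the class of $\bar\sg$
lies in $F^1H^2$. By the formulas above, the three subspaces $H^0$,
$F^2H^2$ and $\bC[\bar\sg]$ of $E$ are positive definite and mutually
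orthogonal. The positive index is then at least $2+h^{2,0}$, a
contradiction. This proves the claim, and with it $h^{2,0}\leq h^{0,2}$.

(a) Here the map in the claim is bijective. Since $\dbar\bar\be=0$, we
can write $\be=\sg+\partial\gamma$ with $\sg$ holomorphic and
$\gamma\in\cA^{1,0}$. The closed real form
$\Om-\sg-\bar\sg-d(\gamma+\bar\gamma)$ has type $(1,1)$.

(b) Here the dimension of $K$ equals the positive index of $E$, so
$K^\perp/K$ is negative definite. Classes in $K$ are represented by
$(3,1)$-forms. So the class of a closed real $(1,1)$-form $x$ lies in
$K^\perp$. If it is nonzero, it does not lie in $K$, and then $2\int
x^2\Om=Q_\Om(x,x)<0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gk}]
We use the operators $C$ and $\Delta$ for $(I_+,\Om)$, and the bigrading
of Proposition \ref{p:bigrading}. On $U_{q,p}$ the operator $C$ is
$(-1)^p$. Since $I_-$ is integrable, $d$ maps $e^{i\Om}S_-^{\leq
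p,\bullet}$ into $e^{i\Om}S_-^{\leq p+1,\bullet}$. As before,
$d=d'_++d'_0+d'_-$ with respect to the index $p$. Now
$d^*=CdC=2d_0'-d$, so $\Delta=4(d_0')^2$. Thus $\Delta$ preserves $p$ as
well as $q$, and $\cH=\bigoplus\cH_{q,p}$.

Harmonic projection preserves the bigrading. The last identity of
Proposition \ref{p:bigrading} therefore gives
\[
e^{i[\Om]}(H^0\oplus H^2)=
[\cH_{0,0}\oplus\cH_{0,2}\oplus\cH_{1,1}\oplus\cH_{2,0}].
\]
Intersecting with $e^{i[\Om]}\cF_1$ replaces $H^2$ by $F^1H^2$ on the
left, and removes $\cH_{2,0}$ on the right. By degeneration,
$h_+^{0,2}=\dim\cH_{2,0}$.

We have $\cH_{0,0}=\bC e^{i\Om}$. Every element of
$\cH_{0,0}\oplus\cH_{2,0}$ has the form $e^{i\Om}(c+\xi)$, where $c$ is
a constant and $\xi$ is a closed $(0,2)$-form for $I_-$. Then $\bar\xi$
is holomorphic for $I_-$, so $\dim\cH_{2,0}\leq h_-^{2,0}$. The second
inequality follows by symmetry.
\end{proof}

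\subsection{Proofs for section \ref{s:pos}}

\begin{proof}[Proof of Lemma \ref{l:low}]
On a compact Riemann surface, a form with positive integral differs from
an area form by a $\ddc$-exact form. This settles the case of curves.

For a surface, pull $\chi$ and $\om$ back to a resolution, and fix a
Gauduchon form $\eta$ there. For small $\eps>0$ the pluriclosed form
$\chi'=\chi-\eps\eta$ has $\int\chi'^2>0$ and $\int\chi'\om>0$. Suppose
that $\int\chi'G=0$ for some Gauduchon form $G$. By (G), some
$\chi'+\ddc u$ is primitive for $G$, so its square is pointwise
nonpositive. This contradicts $\int(\chi'+\ddc u)^2=\int\chi'^2>0$.

So $\int\chi'G$ does not vanish on the convex set of Gauduchon forms. It
is positive for $G=\om+\de\eta$ with $\de>0$ small, and hence for all
$G$. By (L), $\chi+\ddc\psi\geq\eps\eta$ for some $\psi$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:nbhd}]
We use induction on $k=\dim Z$. The case $k=0$ is clear. Let $Y_j$ be
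the $k$-dimensional components of $Z$. On a resolution of $Y_j$, choose
by (D) a function $\psi_j$ which shows that $\chi$ is big and is smooth
outside a proper analytic set $E_j$. Let $Z'$ be the union of the
singular locus of $Z$, its components of dimension less than $k$, and
the images of the $E_j$. By induction, $\chi+\ddc u'>0$ on an open set
$O\supseteq Z'$ for some $u'\in C^\infty(X)$.

Take $r$ as in (P) for $Z'\subset X$. For small $\de>0$, the functions
$\psi_j+\de r$ define a smooth function $\psi$ on the manifold
$Z\setminus Z'$. It tends to $-\infty$ at $Z'$, and $\chi+\ddc\psi>0$ on
$Z\setminus Z'$. Let $w$ be the regularized maximum of $\psi$ and
$u'-c$, where $c$ is a large constant. Then $w=\psi$ near $Z\setminus O$
and $w=u'-c$ near $Z'$. Hence $\chi+\ddc w>0$ on the manifold
$Z\setminus Z'$. Extend $w$ to a smooth function on $X$ that equals
$u'-c$ near $Z'$. If $Z=X$, we are done.

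Otherwise put $\rho=\sum_\nu\xi_\nu|f_\nu|^2$. Here $\{\xi_\nu\}$ is a
partition of unity, and $f_\nu$ is a tuple of local generators of the
ideal of $Z$. At points of $Z$ the form $\ddc\rho$ is semipositive, and
at smooth points its kernel is $TZ$. The form $\chi+\ddc w$ is already
positive in all directions near $Z'$. By compactness of the rest of $Z$,
the form $\chi+\ddc(w+c'\rho)$ is positive at every point of $Z$ when
$c'$ is large.
\end{proof}

If $\Om$ is cohomologous to a closed real $(1,1)$-form $\al$, then for
every curve $C$ and surface $Y$ Stokes' theorem gives
\begin{equation}\label{e:alpha}
\int_C\al=\int_C\om=\int_C\Om>0,\qquad
\int_Y\al^2=\int_Y\al\om=\int_Y\Om^2>0.
\end{equation}
By Lemma \ref{l:low}, $\al$ is big on all curves and surfaces.

\begin{proof}[Proof of Lemma \ref{l:cut}]
By \eqref{e:alpha} and Lemma \ref{l:nbhd}, there are $u\in C^\infty(X)$
and $c\in(0,1]$ such that $\al+\ddc u\geq c\,\om$ on an open set
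$O\supset Z$. Write $\al+\ddc u-\Om=d\kappa$ with $\kappa$ a real
$1$-form on $X$. Take $r$ as in (P), with $\ddc r\geq-\om$. Let $L$ be
so large that $\{r\leq-L\}\subset O$, and put $\de=c/2$. Choose smooth
functions $f$ and $g$ on $\bR$ as follows.
\begin{itemize}
\item $0\leq f\leq1$ and $|f'|\leq2/L$, with $f=1$ on $(-\infty,-2L]$
and $f=0$ on $[-L,\infty)$.
\item $g$ is convex, $0\leq g'\leq\de$, $g$ is constant on
$(-\infty,-3L]$, and $g''\geq\de/(4L)$ on $[-2L,-L]$.
\end{itemize}
The form
\[
\Om'=\Om+d\bigl(f(r)\kappa\bigr)+\ddc g(r)
\]
is smooth and cohomologous to $\Om$, and it equals $\al+\ddc u$ near
$Z$. Away from $Z$,
\[
\Om'=(1-f)\,\Om+f\,(\al+\ddc u)+g'\ddc r+f'\,dr\wedge\kappa
+g''\,i\partial r\wedge\dbar r .
\]
Evaluate this on $(w,Iw)$, where $\om(w,Iw)=1$, and put
$s^2=dr(w)^2+dr(Iw)^2$. The first three terms contribute at least
$c-\de$. The last term is $g''s^2/2\geq0$. Also
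$|(dr\wedge\kappa)(w,Iw)|\leq c_1s$, where $c_1$ depends only on
$\kappa$ and $\om$. So where $f'\neq0$, the last two terms contribute at
least
\[
-\frac{2c_1s}{L}+\frac{\de s^2}{8L}\geq-\frac{8c_1^2}{\de L}.
\]
Hence $\Om'$ tames $I$ when $L$ is large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:div}]
The Bott--Chern group $H^{1,1}_{BC}(X,\bR)$ is finite dimensional, so
the classes of the surfaces in $X$ satisfy a nontrivial linear relation.
A Gauduchon form has positive integral over every surface, so the
relation has coefficients of both signs. We obtain nonzero effective
real divisors $D$ and $D'$, without common components, in the same
Bott--Chern class. Let $x$ be a smooth representative of this class.

Then $\int x\,\Om^2=\int_D\Om^2>0$ and $\int x\,G=\int_DG>0$. Finally,
$\int x^2\Om$ is the integral of $\Om$ over the effective $1$-cycle
$D\cdot D'$, so it is nonnegative.
\end{proof}

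We now work in the setting of \S\ref{ss:vol}. Two identities will be
used repeatedly. If $z$ is a closed $(1,1)$-form, then for reasons of
type
\begin{equation}\label{e:quad}
\int z^2(\om+\ddc\phi)=\int z^2\,\Om=\int z^2\al .
\end{equation}
If $\theta=\chi+\ddc\phi>0$, then by \eqref{e:pf} and Stokes' theorem
\begin{equation}\label{e:mass}
\int\theta\,\om^2+2\int\theta\be\bar\be=\int\theta\,\Om^2=\int\chi\,\Om^2,
\end{equation}
and both terms on the left are nonnegative.

\begin{proof}[Proof of Proposition \ref{p:convex}]
If $\theta=\chi_t+\ddc\phi>0$, then $\theta+\be+\bar\be$ is a closed
form cohomologous to $(1+t)\al$. By \eqref{e:pf}, we get
$0<\int\theta^3\leq(1+t)^3\mathsf V$. This proves the first two
assertions.

Since $\chi_t$ is pluriclosed, $\int\chi_t(\ddc\phi)^2=0$. Also
$\int(\ddc\phi)^3=0$. Since $\al$ is closed and $\om$ is pluriclosed,
the form $\tau=\ddc(\chi_t^2)=\ddc(\om^2)$ does not depend on $t$.
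Therefore
\[
\int(\chi_t+\ddc\phi)^3=p(t)+3\int\phi\,\tau,\qquad\text{where }
p(t)=\int\chi_t^3 .
\]
It follows that $v=p+3\ell$, where
\[
\ell(t)=\inf\Bigl\{\int\phi\,\tau\ \Big|\ \om+t\al+\ddc\phi>0\Bigr\}.
\]
The function $\ell$ is finite on $J$, because $v\geq0$. It is convex,
because the pairs $(t,\phi)$ with $\om+t\al+\ddc\phi>0$ form a convex
set and $\int\phi\,\tau$ is linear in $\phi$. Finally, by
\eqref{e:quad},
\[
p''(t)=6\int\al^2(\om+t\al)=6(1+t)\mathsf V>0\qquad\text{on } J.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:big}]
Put $\chi^{(j)}=a_j\om+b_j\al$. Let $G$ be a Gauduchon form, normalized
by $\int\om G=1$. By (TW) there is $\theta=\chi^{(j)}+\ddc\phi>0$ with
$\theta^3=m\,\om G$ for a constant $m$. Integrating, $m=\int\theta^3\geq\de$.

At a given point, diagonalize $\theta$ with respect to $\om$. Let
$\lambda_k$ be its eigenvalues, and let $g_k>0$ be the corresponding
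diagonal entries of $G$. The inequality
\[
\Bigl(\sum_k\lambda_kg_k\Bigr)
(\lambda_1\lambda_2+\lambda_1\lambda_3+\lambda_2\lambda_3)
\geq\lambda_1\lambda_2\lambda_3\sum_kg_k
\]
says that, as densities,
\[
(\theta G)\cdot(\theta^2\om)\geq\tfrac13\,\theta^3\cdot(\om G)
=\tfrac m3\,(\om G)^2.
\]
By the Cauchy--Schwarz inequality, $\int\theta
G\cdot\int\theta^2\om\geq\de/3$.

The form $z=\theta-a_j\om$ is closed, and
$\theta^2=z^2+2a_j\theta\om-a_j^2\om^2$. By \eqref{e:quad},
\[
\int\theta^2\om=b_j^2\mathsf V+2a_j\int\theta\,\om^2-a_j^2\int\om^3.
\]
By \eqref{e:mass}, this is bounded independently of $j$ and $G$. Hence
$\int\chi^{(j)}G=\int\theta G\geq\eps$, with $\eps>0$ independent of $j$
and $G$. In the limit, $\int(a\om+b\al-\eps\om)\,G\geq0$ for all
Gauduchon forms $G$. Now apply (L).
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:mono}]
Let $t\in J$ be positive, and let $\theta=\chi_t+\ddc\phi>0$. Let
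$G=\rho\,\theta^2$ be the Gauduchon form given by (G).

We first show that $\int\al G>0$. Suppose that $z$ is a closed real
$(1,1)$-form with $\int zG=0$. By (G), some $z'=z+\ddc u$ is primitive
for $\theta$, so that $z'^2\theta\leq0$ pointwise. By \eqref{e:quad},
\[
(1+t)\int z^2\al=\int z'^2\theta\leq0 .
\]
Consequently $\int zG\neq0$ whenever $\int z^2\al>0$. This applies to
$z=\al$. It also applies to $z=x+s\al$ for every $s>0$, where $x$ is
given by Lemma \ref{l:div}. Since $\int xG>0$, it follows that $\int\al
G>0$.

By (TW) there is $\theta_0=\om+\ddc\phi_0>0$ with
$\theta_0^3=e^{c}\theta^3$ for a constant $c$. The inequality between
the arithmetic and geometric means gives $\theta_0\theta^2\geq
e^{c/3}\theta^3$. Multiply by $\rho$ and integrate:
\[
e^{c/3}\int\theta G\leq\int\theta_0G=\int\theta G-t\int\al G<\int\theta G.
\]
So $c<0$, and $v(0)\leq\int\theta_0^3<\int\theta^3$. Take the infimum
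over $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:kahler}]
Let $\Om$ be a taming form cohomologous to $\al$. If $X$ contains only
finitely many surfaces, we use Lemma \ref{l:cut} to choose $\Om$ so that
$\be$ vanishes near all of them.

\smallbreak\noindent\emph{Step 1: subvarieties.}
For a curve $C$ and a surface $Y$, \eqref{e:alpha} gives
\begin{gather*}
\int_C\chi_t=(1+t)\int_C\Om,\qquad
\int_Y\chi_t\om=\int_Y\om^2+t\int_Y\Om^2,\\
\int_Y\chi_t^2=\int_Y\om^2+(2t+t^2)\int_Y\Om^2 .
\end{gather*}
These numbers are positive for $t\geq0$. If $X$ contains only finitely
many surfaces, then $\int_Y\om^2=\int_Y\Om^2$, and they are positive for
all $t>-1$. Call $t$ \emph{good} if $t\geq0$, or if $t>-1$ and $X$
contains only finitely many surfaces. By Lemma \ref{l:low}, $\chi_t$ is
big on all curves and surfaces when $t$ is good.

Let $t_*$ be a finite endpoint of $J$ which is good. We claim that
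\begin{equation}\label{e:collapse}
v(t)\to0\quad\text{as } t\to t_*,\ t\in J.
\end{equation}
Indeed, otherwise $\chi_{t_*}$ is big on $X$ by Lemma \ref{l:big}. It is
then ample by Lemma \ref{l:nbhd}. So $t_*\in J$, which is impossible
because $J$ is open.

\smallbreak\noindent\emph{Step 2: $J$ contains $[0,\infty)$.}
Suppose that $t_+=\sup J$ is finite. It is good, so $v(t)\to0$ as $t\to
t_+$. By Proposition \ref{p:convex}, the nonnegative function $v$ is
strictly convex. It must therefore be positive and strictly decreasing
on $J$.

If $X$ contains infinitely many surfaces, this contradicts Lemma
\ref{l:mono}. Otherwise, consider $t_-=\inf J\geq-1$. For $t_-<t<0$ we
have
\[
0<v(0)<v(t)\leq(1+t)^3\mathsf V .
\]
Hence $t_->-1$, so $t_-$ is good. The same inequalities then contradict
\eqref{e:collapse} at $t_-$.

\smallbreak\noindent\emph{Step 3: the limit.}
By Step 2, the form $\al+s\om$ is ample for every $s>0$. Let
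$\theta=\al+s\om+\ddc\phi>0$. The closed form $\theta+s(\be+\bar\be)$ is
cohomologous to $(1+s)\al$. By \eqref{e:pf} and \eqref{e:mass},
\[
\int\theta^3=(1+s)^3\mathsf V-6s^2\int\theta\be\bar\be
\geq(1+s)^3\mathsf V-3s^2\Bigl(\mathsf V+s\int\om\,\Om^2\Bigr).
\]
So $v(\al+s\om)\geq\mathsf V/2$ for small $s$, and $\al$ is big on $X$
by Lemma \ref{l:big}. It is big on all curves and surfaces by
\eqref{e:alpha}. By Lemma \ref{l:nbhd}, $\al+\ddc u>0$ for some smooth
$u$. This form is closed, so it is a K\"ahler form.
\end{proof}

\subsection{Proofs for section \ref{s:intro}}

\begin{proof}[Proof of Theorem \ref{it:1}]
The dichotomy and part (b) are contained in Proposition \ref{p:dich}. In
case (a), that proposition provides $\sg$ and a closed real $(1,1)$-form
$\al$ cohomologous to $\Om-\sg-\bar\sg$. The latter form is closed and
tames $I$, so Theorem \ref{t:kahler} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{it:2}]
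In each case we exclude part (b) of Theorem \ref{it:1}. The
$\partial\dbar$-lemma implies Hodge symmetry, which settles (a).

For (b), (c) and (d), it suffices to find a closed real $(1,1)$-form $x$
which is not exact and has $\int x^2\Om\geq0$. In (b) we use Lemma
\ref{l:div}. In (c) we take $x=i\varphi\wedge\bar\varphi$, where
$\varphi\neq0$ is a holomorphic $1$-form. This form is closed by Theorem
\ref{t:hodge}, and it satisfies $x^2=0$ and $\int x\,\Om^2>0$. In (d) we
take a Chern form.

In (e), the Hodge numbers are upper semicontinuous, and their sum is
constant by Theorem \ref{t:hodge}. They are therefore constant in the
family, so $h^{0,2}=h^{2,0}$.

If $h^{0,2}=0$, then $h^{2,0}=0$ by Theorem \ref{it:1}. So $X$ is
K\"ahler, and it is projective by Kodaira's theorem. If the canonical
bundle is trivial, then $h^{0,2}=h^{3,1}=h^{0,1}\leq b_1$, by Serre
duality and Theorem \ref{t:hodge}.
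\end{proof}

\begin{proof}[Proof of Theorem \ref{it:3}]
Both complex structures are tamed by $\Om$. Propositions \ref{p:gk} and
\ref{p:dich} give
\[
h_+^{0,2}\leq h_-^{2,0}\leq h_-^{0,2}\leq h_+^{2,0}\leq h_+^{0,2}.
\]
So all four numbers are equal, and Theorem \ref{it:1}(a) applies to
$I_+$ and to $I_-$.
\end{proof}

\begin{thebibliography}{AFSU}

\bibitem[AFSU]{AFSU} V.~Apostolov, X.~Fu, J.~Streets and Y.~Ustinovskiy,
\emph{The generalized K\"ahler Calabi--Yau problem}, arXiv preprint,
2022.

\bibitem[BB]{BB} O.~Ben-Bassat and M.~Boyarchenko, \emph{Submanifolds of
generalized complex manifolds}, J. Symplectic Geom. \textbf{2} (2004);
arXiv:math/0309013.

\bibitem[Bu]{Bu} N.~Buchdahl, \emph{On compact K\"ahler surfaces}, Ann.
Inst. Fourier \textbf{49} (1999).

\bibitem[Ca]{Ca} G.~R.~Cavalcanti, \emph{Hodge theory of SKT manifolds},
Adv. Math. \textbf{374} (2020).

\bibitem[Ch1]{Ch1} I.~Chiose, \emph{Obstructions to the existence of
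K\"ahler structures on compact complex manifolds}, Proc. Amer. Math.
Soc. \textbf{142} (2014).

\bibitem[Ch2]{Ch2} I.~Chiose, \emph{The K\"ahler rank of compact complex
manifolds}, J. Geom. Anal. \textbf{26} (2016).

\bibitem[De]{De} J.-P.~Demailly, \emph{Regularization of closed positive
currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992).

\bibitem[DP]{DP} J.-P.~Demailly and M.~P\u aun, \emph{Numerical
characterization of the K\"ahler cone of a compact K\"ahler manifold},
Ann. of Math. \textbf{159} (2004).

\bibitem[DiP]{DiP} S.~Dinew and D.~Popovici, \emph{A generalised volume
invariant for Aeppli cohomology classes of Hermitian-symplectic
metrics}, Adv. Math. \textbf{393} (2021).

\bibitem[EFG]{EFG} N.~Enrietti, A.~Fino and G.~Grantcharov, \emph{Tamed
symplectic forms and generalized geometry}, J. Geom. Phys. \textbf{71}
(2013).

\bibitem[EFV]{EFV} N.~Enrietti, A.~Fino and L.~Vezzoni, \emph{Tamed
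symplectic forms and strong K\"ahler with torsion metrics}, J.
Symplectic Geom. \textbf{10} (2012).

\bibitem[FKV]{FKV} A.~Fino, H.~Kasuya and L.~Vezzoni, \emph{SKT and
tamed symplectic structures on solvmanifolds}, Tohoku Math. J.
\textbf{67} (2015).

\bibitem[Ga]{Ga} P.~Gauduchon, \emph{Le th\'eor\`eme de
l'excentricit\'e nulle}, C. R. Acad. Sci. Paris \textbf{285} (1977).

\bibitem[Go]{Go} R.~Goto, \emph{Deformations of generalized complex and
generalized K\"ahler structures}, J. Differential Geom. \textbf{84}
(2010).

\bibitem[Gu1]{Gu1} M.~Gualtieri, \emph{Generalized geometry and the
Hodge decomposition}, arXiv:math/0409093.

\bibitem[Gu2]{Gu2} M.~Gualtieri, \emph{Branes on Poisson varieties}, in:
The many facets of geometry, Oxford Univ. Press, 2010.

\bibitem[GL]{GL} V.~Guedj and C.~H.~Lu, \emph{Quasi-plurisubharmonic
envelopes 2: bounds on Monge--Amp\`ere volumes}, Algebr. Geom.
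\textbf{9} (2022).

\bibitem[La]{La} A.~Lamari, \emph{Courants k\"ahl\'eriens et surfaces
compactes}, Ann. Inst. Fourier \textbf{49} (1999).

\bibitem[LZ]{LZ} T.-J.~Li and W.~Zhang, \emph{Comparing tamed and
compatible symplectic cones and cohomological properties of almost
complex manifolds}, Comm. Anal. Geom. \textbf{17} (2009).

\bibitem[Po]{Po} D.~Popovici, \emph{Sufficient bigness criterion for
differences of two nef classes}, Math. Ann. \textbf{364} (2016).

\bibitem[ST]{ST} J.~Streets and G.~Tian, \emph{A parabolic flow of
pluriclosed metrics}, Int. Math. Res. Not. (2010).

\bibitem[TW]{TW} V.~Tosatti and B.~Weinkove, \emph{The complex
Monge--Amp\`ere equation on compact Hermitian manifolds}, J. Amer. Math.
Soc. \textbf{23} (2010).

\bibitem[Ve]{Ve} M.~Verbitsky, \emph{Rational curves and special metrics
on twistor spaces}, Geom. Topol. \textbf{18} (2014).

\end{thebibliography}

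\end{document}
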